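\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}

\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Mc}{\mathcal M}
\DeclareMathOperator{\Age}{Age}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{Quasi-polynomials and profiles of hereditary classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The profile $\varphi(n)$ of a relational structure counts its $n$-element substructures up to isomorphism. Assume that the arities are bounded or that the kernel is finite. We show that a polynomially bounded profile is of quasi-polynomial type, and that the polynomials describing it share their degree and leading coefficient. This solves a problem of Pouzet and Thi\'ery. For bounded arities the result holds for every hereditary class of finite structures, and in both cases it is enough to have the polynomial bound for infinitely many $n$. As an application we obtain a proof of Cameron's conjecture on orbit growth, a theorem of Falque and Thi\'ery, that needs no classification of groups.
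\end{abstract}
\maketitle

\section*{Introduction}

Our results resemble a theorem of Herzog, Puthenpurakal and Verma. In \cite{HPV} they considered a Noetherian family of graded ideals $(I_k)$ in a polynomial ring and a graded ideal $J\subset I_1$. They proved that the multiplicity of $I_k/J^k$ is eventually a quasi-polynomial with constant leading coefficient. The module $\bigoplus_k I_k/J^k$ need not be finitely generated, and they get around this in two steps. Quasi-polynomiality is obtained from a finitely generated substitute with the same numerical function. The original module is then shown to be \emph{quasi-finite}, which provides an element of degree one acting injectively in large degrees. This element compares neighboring values of the function and removes the period from the leading term. We apply the second step to a counting problem in which the natural graded algebra also fails to be finitely generated.

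A \emph{relational structure} $R$ is a set $V$ with a family of relations $\rho_i\subset V^{n_i}$. The family of arities $(n_i)$, which may be infinite, is its \emph{signature}. Substructures are always induced, and $R-Y$ is the substructure on $V\setminus Y$. A \emph{hereditary class} $\Cc$ is a class of finite structures of one signature, closed under isomorphism and under taking substructures. Its \emph{profile} $\varphi_\Cc(n)$ is the number of isomorphism types of $n$-element members. \emph{All profiles in this paper are assumed to take finite values.} The finite structures that embed in $R$ form a hereditary class $\Age(R)$, whose profile is written $\varphi_R$. The \emph{kernel} of $R$ is the set of points $x$ with $\Age(R-x)\neq\Age(R)$.

A function $\varphi$ is of \emph{quasi-polynomial type} if there are $P_0,\ldots,P_{g-1}\in\QQ[x]$ with $\varphi(n)=P_i(n)$ for all large $n\equiv i \pmod g$. Suppose that $R$ has bounded arities or a finite kernel. Pouzet and Thi\'ery \cite{PT} (see also \cite{P3}) raised the following problem.
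\begin{equation*}
\text{If $\varphi_R$ is bounded by a polynomial, is it of quasi-polynomial type?}\tag{$*$}
\end{equation*}
We show in Theorems \ref{kernel} and \ref{bounded} that the answer is yes. More precisely, let $\Cc$ be the age of a structure with finite kernel, or any hereditary class with bounded arities, and suppose that $\Cc$ has arbitrarily large members. Then either $\varphi_\Cc(n)/n^D\to\infty$ for every $D$, or $\varphi_\Cc$ is of quasi-polynomial type and
\[
\varphi_\Cc(n)=an^k+O(n^{k-1})\qquad\text{with } k\in\NN \text{ and } 0<a\in\QQ .
\]
This covers, for instance, all hereditary classes of directed graphs and of $r$-uniform hypergraphs.

We recall what was known. Under the hypotheses of $(*)$, Pouzet proved in 1978 that the profile of an infinite structure lies between two positive multiples of some $n^k$, and that without a polynomial bound it outgrows every polynomial; see \cite{P2,P3}. Cameron \cite{C1} conjectured that the number of orbits of a permutation group on $n$-sets, if polynomially bounded, is asymptotic to $an^k$. Falque and Thi\'ery \cite{FT} proved this by classifying the groups in question, and they showed moreover that the orbit algebra is finitely generated. Pouzet and Thi\'ery \cite{PT} answered $(*)$ for structures with a finite monomorphic decomposition, a condition that already fails for an infinite matching. The answer is also known for tournaments \cite{BP} and for permutations and other ordered structures \cite{KK,BBM,OP}. For hereditary classes of graphs the estimate $an^k+O(n^{k-1})$ is due to Balogh, Bollob\'as, Saks and S\'os \cite{BBSS}. To our knowledge both $(*)$ and the existence of the constant $a$ were open in general.

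The profile is the Hilbert function of a graded algebra introduced by Cameron \cite{C2}, which need not be finitely generated even when the growth is polynomial \cite{PT}. It has a distinguished element $e$ of degree one. For the age of an infinite structure $e$ is a regular element, and the profile is non-decreasing; these facts are due to Cameron and Pouzet. For a hereditary class $e$ may be a zero divisor, and quasi-finiteness in the sense of \cite{HPV} is the appropriate substitute. In Section 1 we determine when it holds. The element $e$ is used twice: first to spread a polynomial bound from a sparse set of values of $n$, and finally to compare the polynomials $P_i$.

The new combinatorial work goes into quasi-polynomiality. In Section 2 we consider structures $M(d)$, $d\in\NN^m$, made of $d_i$ interchangeable columns of the $i$th kind. They are a variant of Pouzet's almost multichainable structures. We prove that under polynomial growth the order of the columns is irrelevant, even for incomplete columns (Theorem \ref{commute}). In Section 3 we deduce that the relation $M(d)\cong M'(d')$ is definable in Presburger arithmetic (Theorem \ref{presburger}). This takes the place of finite generation, as it does in the work of Dao and Monta\~no \cite{DM} on monomial ideals.

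In Sections 4 and 5 we show that finitely many families $M(d)$ exhaust the classes under consideration. For ages, the link between polynomial growth and almost multichainable structures goes back to Pouzet \cite{P2,P3}. We give complete proofs of the versions we need.

\section{The profile as a Hilbert function}

Let $\Cc$ be a hereditary class, and let $B_n$ be the space of isomorphism invariant $\QQ$-valued functions on its $n$-element members. Then $B=\bigoplus_{n\geq0}B_n$ is a graded algebra, the product of $f\in B_m$ and $h\in B_n$ being
\[
(fh)(X)=\sum_{Y\subset X,\ |Y|=m}f(Y)\,h(X-Y).
\]
We have $\dim B_n=\varphi_\Cc(n)$. Let $e\in B_1$ be the constant function $1$, and regard $B$ as a module over the standard graded algebra $\QQ[e]$. Following \cite{HPV}, we call $B$ \emph{quasi-finite} if $H^0_{(e)}(B)_n=0$ for $n\gg0$. Equivalently, $e$ is \emph{filter-regular}, that is, $e\colon B_n\to B_{n+1}$ is injective for $n\gg0$. A member of $\Cc$ is \emph{maximal} if it embeds in no larger member.

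\begin{Proposition}\label{filter}
\begin{enumerate}[\rm (a)]
\item If $\Cc$ has no maximal member with $n$ or more elements, then $e\colon B_n\to B_{n+1}$ is injective.
\item $B$ is quasi-finite if and only if $\Cc$ has finitely many maximal members up to isomorphism.
\item Suppose that $B$ is quasi-finite and that $\varphi_\Cc$ is of quasi-polynomial type, given by $P_0,\ldots,P_{g-1}$. Then $\varphi_\Cc$ is eventually non-decreasing, and the $P_i$ are all zero or all have the same leading term.
\end{enumerate}
\end{Proposition}

\begin{proof}
(a) Let $f\in B_n$ with $ef=0$, and let $Y\in\Cc$ have $n$ elements. By hypothesis $Y$ embeds in some $X\in\Cc$ with $2n+1$ elements. The inclusion matrix of the $n$-subsets against the $(n+1)$-subsets of $X$ is invertible over $\QQ$, by \cite{G,K}. Hence $f$ vanishes on all $n$-subsets of $X$, and $f(Y)=0$.

(b) One implication follows from (a). For the other, note that $e$ annihilates the indicator function of the isomorphism type of a maximal member.

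(c) We argue as in \cite[Section 2]{HPV}. Since $e$ is filter-regular, $\varphi_\Cc(n)\leq\varphi_\Cc(n+1)$ for $n\gg0$. Therefore
\[
P_0(gm)\leq P_i(gm+i)\leq P_0(gm+g)\qquad\text{for } m\gg0,
\]
and the assertion follows on letting $m\to\infty$.
\end{proof}

We call $\Cc$ \emph{slow} if there is a $D$ such that $\varphi_\Cc(n)\leq n^D$ for infinitely many $n$. Thus $\Cc$ fails to be slow exactly when $\varphi_\Cc(n)/n^D\to\infty$ for all $D$. Hereditary subclasses of a slow class are slow.

\begin{Corollary}\label{marked}
Let $R$ be an infinite structure with slow age, and let $c\in\NN$. Let $\psi_c(n)$ be the number of isomorphism types of members of $\Age(R)$ with $c$ labelled points and at most $n$ further points. Then there is a $D$ such that $\psi_c(n)\leq n^{D}$ for infinitely many $n$.
\end{Corollary}

\begin{proof}
$\Age(R)$ has no maximal member, so $\varphi_R$ is non-decreasing by Proposition \ref{filter}(a). Hence $\psi_c(n)\leq(n+1)(n+c)^c\varphi_R(n+c)$.
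\end{proof}

Quasi-finiteness is not automatic, even for a bounded profile.

\begin{Example}\label{bad}
Let $S\subset\{2,3,\ldots\}$, and take one $n$-ary relation $\rho_n$ for each $n\in S$. Let $X_n$ be the $n$-element structure in which $\rho_n$ consists of all tuples with distinct entries and the other relations are empty. The $X_n$, together with the structures in which all relations are empty, form a hereditary class. Its profile is $2$ on $S$ and $1$ elsewhere, and every $X_n$ is maximal. If $S$ consists of the positive even numbers, the conclusion of Proposition \ref{filter}(c) fails. If $S$ consists of the primes, the profile is not of quasi-polynomial type.
\end{Example}

\section{Rearranging the columns of a frame}

We write $\NN_+=\{1,2,\ldots\}$ and $[n]=\{1,\ldots,n\}$. A \emph{local isomorphism} of a structure is an isomorphism between two of its substructures. A map is \emph{over $F$} if it is the identity on $F$.

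Let $F$ be a finite set, and let $K_1,\ldots,K_m$ ($m\geq0$) be disjoint non-empty finite sets with union $K$. In the set $F\sqcup(\NN_+\times K)$ we call $F$ the \emph{fixed part} and $\NN_+\times K_i$ the $i$th \emph{block}. This block has \emph{width} $|K_i|$, \emph{columns} $\{t\}\times K_i$ and \emph{rows} $\NN_+\times\{\kappa\}$, $\kappa\in K_i$. A \emph{shift} is a partial map which is the identity on $F$ and has the form $(t,\kappa)\mapsto(f_i(t),\kappa)$ on the $i$th block, where each $f_i$ is a strictly increasing partial function.

\begin{Definition}
A \emph{frame} is a structure $M$ on such a set for which all shifts are local isomorphisms. For $d\in\NN^m$ we let $M(d)$ be the substructure on $F\sqcup\bigsqcup_i([d_i]\times K_i)$. A class of finite structures, hereditary or not, is \emph{tame} if there are finitely many frames such that each member is isomorphic to $M(d)$ for one of these frames $M$ and some $d$.
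\end{Definition}

A substructure of $M(d)$ may have incomplete columns, and we record these by a word. A \emph{letter} is a non-empty subset of $K$. For a word $w=w_1\cdots w_\ell$ put $V(w)=\{(t,\kappa):\kappa\in w_t\}$, and let $M[w]$ be the substructure on $F\sqcup V(w)$. Up to a shift, every finite substructure containing $F$ has this form, and $M(d)\cong M[K_1^{d_1}\cdots K_m^{d_m}]$.

\begin{Theorem}\label{commute}
Let $M$ be a frame with slow age. If $w'$ is obtained from $w$ by permuting the letters, then $M[w]\cong M[w']$ over $F$.
\end{Theorem}

\begin{proof}
We may assume that $K\neq\emptyset$. We may also assume that all arities are at most some $r$. Indeed, forgetting the relations of arity $>r$ leaves a frame with slow age. If the theorem holds for each of these frames, then one of the finitely many bijections $V(w)\to V(w')$ works for all $r$.

Call a bijection $V(w)\to V(w')$ \emph{neutral} if, for all words $u$ and $v$, it gives an isomorphism $M[uwv]\to M[uw'v]$ when extended by the identity on $F$, $V(u)$ and $V(v)$. Write $w\approx w'$ if a neutral bijection exists. This is a congruence on the monoid of words, and it suffices to show that the quotient is commutative. The idea is that of Levi's lemma for partially commutative monoids.

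A subset of $V(w)$ determines a word, by dropping the positions that it does not meet. With this convention the restriction of a neutral bijection to a subset is neutral. Moreover, neutrality only has to be tested for $u=v=K^r$, the word consisting of $r$ letters $K$. This is because a tuple of length at most $r$ meets at most $r$ positions of $u$ and of $v$, and these can be shifted. Label the $c=|F|+2r|K|$ points of $M[K^rwK^r]$ outside $V(w)$. We see that the words with $|V(w)|\leq n$ fall into at most $\psi_c(n)$ classes under $\approx$.

Call a letter an \emph{atom} if it is not equivalent to a word of length at least two. By induction on its cardinality, every letter is equivalent to a product of atoms. So we must show that $ab\approx ba$ for atoms $a\not\approx b$.

Let $\ell=\lfloor n/|K|\rfloor$. By Corollary \ref{marked} we can choose $n$ with $2^\ell>\psi_c(n)$. Then two different words $w,w'\in\{a,b\}^\ell$ admit a neutral bijection $f$. Restrict $f$ to the points at one position of $w$. As that letter is an atom, the image lies at a single position of $w'$. The same holds for $f^{-1}$. Thus $f$ induces a bijection between the positions of $w$ and $w'$, and corresponding letters are equivalent, hence equal.

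If this bijection preserved the relative order of every pair formed by an $a$ and a $b$, we would have $w=w'$. So it reverses one such pair. Restricting $f$ to this pair gives $ab\approx ba$.
\end{proof}

Let $a_1,\ldots,a_q$ be letters. The structures $M[a_1^{d_1}\cdots a_q^{d_q}]$ are compatible under shifts. Hence they are the structures $\widetilde M(d)$ of a frame $\widetilde M=M\langle a_1,\ldots,a_q\rangle$ with $q$ blocks, of widths $|a_1|,\ldots,|a_q|$. Clearly $\Age(\widetilde M)\subset\Age(M)$.

\begin{Corollary}\label{frametame}
If the age of a frame $M$ is slow, then it is tame.
\end{Corollary}

\begin{proof}
Let $a_1,\ldots,a_q$ be all the letters. By Theorem \ref{commute} the frames $M\langle a_1,\ldots,a_q\rangle-Y$, with $Y\subset F$, account for all members of $\Age(M)$.
\end{proof}

\section{The isomorphism type of $M(d)$ as a function of $d$}

A subset of $\NN^s$ is a \emph{Presburger set} if it is first order definable in $(\NN,+,<)$. We use two standard facts. First, by Dickson's lemma a subset of $\NN^s$ that is closed downwards is a finite union of \emph{boxes} $J_1\times\cdots\times J_s$, where each $J_i$ is $\NN$ or a single number. In particular it is a Presburger set. Secondly, if $T\subset\NN^s\times\NN$ is a Presburger set with finite fibers over $\NN$, then $n\mapsto\#\{d:(d,n)\in T\}$ is of quasi-polynomial type \cite[Theorem 1.10]{W}.

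\begin{Theorem}\label{presburger}
Let $M$ and $M'$ be frames of the same signature with slow ages. Then
\[
\Gamma(M,M')=\{(d,d'):M(d)\cong M'(d')\}
\]
is a Presburger set.
\end{Theorem}

\begin{Corollary}\label{conclusion}
Let $\Cc$ be a hereditary class which is slow and tame. Then $\varphi_\Cc$ is of quasi-polynomial type and eventually non-decreasing. If $\Cc$ has arbitrarily large members, then
\[
\varphi_\Cc(n)=an^k+O(n^{k-1})\qquad\text{and}\qquad
\sum_{n\geq0}\varphi_\Cc(n)z^n=\frac{Q(z)}{(1-z)(1-z^g)^k}
\]
for some $k\in\NN$, $g\in\NN_+$, $0<a\in\QQ$ and $Q\in\ZZ[z]$.
\end{Corollary}

The obstacle to Theorem \ref{presburger} is that an isomorphism need not respect columns. We say that $M'$ \emph{splits} the $i$th block of $M$ if, for every $n$, there is an embedding $M(n,\ldots,n)\to M'$ which maps no column of the $i$th block into a column of $M'$. Such a block can be replaced by two narrower ones.

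\begin{Lemma}\label{split}
Suppose that $\Age(M)$ is slow and that $M'$ splits the first block of $M$. Then $K_1$ is a disjoint union of two letters $a$ and $b$ such that, with $\widetilde M=M\langle a,b,K_2,\ldots,K_m\rangle$,
\[
M(d_1,\ldots,d_m)\cong\widetilde M(d_1,d_1,d_2,\ldots,d_m)\qquad\text{for all } d.
\]
\end{Lemma}

\begin{proof}
Fix $n\geq2$. For every $N\geq n$ there is an embedding $f\colon M(N,n,\ldots,n)\to M'$ which maps no column of the first block into a column. Let $Z$ be the part of its domain outside the first block; it does not depend on $N$. Order the columns of $M'$ block by block. If $f(x)$ is not in the fixed part $F'$ of $M'$, let $\pi(x)$ be the column of $f(x)$. To \emph{compare} two columns means to say which of $<$, $=$, $>$ holds.

Take $N$ large, and discard the columns of the first block whose images meet $F'$. By Ramsey's theorem we can keep $2n$ of the others, renumbered $1,\ldots,2n$, so that for all $\kappa,\lambda\in K_1$:
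\begin{enumerate}[\rm (i)]
\item the row of $f(t,\kappa)$ does not depend on $t$;
\item for $z\in Z$ with $f(z)\notin F'$, the comparison of $\pi(t,\kappa)$ with $\pi(z)$ does not depend on $t$;
\item the comparison of $\pi(s,\kappa)$ with $\pi(t,\lambda)$ depends only on $\kappa$, $\lambda$ and the comparison of $s$ with $t$.
\end{enumerate}
Let $p(t)=\min_\kappa\pi(t,\kappa)$, and let $L\subset K_1$ be the set where the minimum is attained. By (iii) it does not depend on $t$, and $L\neq K_1$ by the choice of $f$. By (i) the function $p$ is injective, so by (iii) it is strictly monotone.

Put $(a,b)=(L,K_1\setminus L)$ if $p$ increases, and $(a,b)=(K_1\setminus L,L)$ if $p$ decreases. Let $\kappa\in a$, $\lambda\in b$ and $s\leq t$. In the first case $\pi(s,\kappa)=p(s)\leq p(t)<\pi(t,\lambda)$, and in the second case $\pi(s,\kappa)>p(s)\geq p(t)=\pi(t,\lambda)$. So the comparison of $\pi(s,\kappa)$ with $\pi(t,\lambda)$ is the same for $s<t$ as for $s=t$.

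Define $h$ on $M(n,\ldots,n)$ to be the identity on $Z$, and
\[
h(t,\kappa)=(2t-1,\kappa)\ \text{ for }\kappa\in a,\qquad h(t,\lambda)=(2t,\lambda)\ \text{ for }\lambda\in b.
\]
By (i)--(iii) and the previous paragraph, $fhf^{-1}$ fixes the points of $F'$ in its domain and preserves rows and all comparisons of columns. It is therefore a restriction of a shift of $M'$. Hence $h$ is a local isomorphism of $M$.

One pair $(a,b)$ occurs for infinitely many $n$. For this pair we obtain $M(d)\cong M[(ab)^{d_1}K_2^{d_2}\cdots K_m^{d_m}]$ for all $d$. By Theorem \ref{commute} we may replace $(ab)^{d_1}$ by $a^{d_1}b^{d_1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{presburger}]
We use induction on the sum of the squares of the widths of all blocks of $M$ and $M'$. If there are no blocks, there is nothing to prove. If one frame splits a block of the other, then by Lemma \ref{split} the set $\Gamma(M,M')$ is the preimage under a linear map of a set covered by the induction hypothesis.

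So assume that no block is split. Then there is an $n$ with the following property. If all entries of $d$ and $d'$ are at least $n$ and $f\colon M(d)\to M'(d')$ is an isomorphism, then in each block fewer than $n$ columns fail to be mapped into a column, and likewise for $f^{-1}$.

Call a column \emph{matched} if $f$ (or $f^{-1}$) maps it \emph{onto} a column. If $f$ maps a column onto a proper subset of a column $C'$, then $f^{-1}$ does not map $C'$ into a column. There are boundedly many such $C'$, each of bounded size. By symmetry, the total number of unmatched columns is at most a constant $c$.

Now let $f\colon M(d)\to M'(d')$ be any isomorphism. Let $u_i$ and $u'_j$ be the numbers of unmatched columns in the blocks of $M(d)$ and $M'(d')$. Let $n_{ij}$ be the number of columns of the $i$th block that are mapped onto columns of the $j$th block. Then
\[
d_i=u_i+\sum_jn_{ij},\qquad d'_j=u'_j+\sum_in_{ij}.
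\]
Deleting a matched column and its image lowers one $n_{ij}$ by one and leaves $u$ and $u'$ unchanged. So for fixed $u,u'$ the set of matrices $(n_{ij})$ that occur is closed downwards. It follows that the pairs $(d,d')$ admitting an isomorphism with at most $c$ unmatched columns form a Presburger subset of $\Gamma(M,M')$. It contains all pairs in $\Gamma(M,M')$ whose entries are at least $n$.

There remain the pairs in which some entry has one of the values $t<n$. Fix this entry and its value, and replace the corresponding block by its first $t$ columns, added to the fixed part. The new frame has one block less and a slow age, so the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conclusion}]
For each frame $M$ the set $\{d:M(d)\in\Cc\}$ is closed downwards, hence a finite union of boxes. A box defines a new frame, in which the blocks of prescribed finite length are added to the fixed part. Thus there are frames $M_1,\ldots,M_q$ such that the members of $\Cc$ are, up to isomorphism, exactly the $M_p(d)$. Their ages lie in $\Cc$ and so are slow.

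Let $T_p$ be the set of $d$ for which no lexicographically smaller pair $(p',d')$ satisfies $M_{p'}(d')\cong M_p(d)$. It is a Presburger set by Theorem \ref{presburger}. The cardinality $|M_p(d)|$ is an affine function of $d$ with positive coefficients, and
\[
\varphi_\Cc(n)=\sum_{p=1}^q\#\{d\in T_p:|M_p(d)|=n\}.
\]
Hence $\varphi_\Cc$ is of quasi-polynomial type, say of period $g$.

A maximal member of $\Cc$ must come from a frame $M_p$ without blocks. By Proposition \ref{filter}(b) the algebra $B$ is quasi-finite. Proposition \ref{filter}(c) now gives the monotonicity and, if $\Cc$ has arbitrarily large members, a common leading term $an^k$. Then $\varphi_\Cc(n)-\varphi_\Cc(n-1)$ is of quasi-polynomial type with period $g$ and degree less than $k$, which gives the form of the series.
\end{proof}

The second coefficient need not be constant. The graphs of maximal degree at most one have profile $\lfloor n/2\rfloor+1$.

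\section{Asymptotic behavior of the profile; the case of a finite kernel}

In this section the signature is arbitrary.

\begin{Theorem}\label{kernel}
Let $R$ be a structure with finite kernel and slow age. Then $\Age(R)$ is tame. Consequently $\varphi_R$ is of quasi-polynomial type, and if $R$ is infinite then $\varphi_R(n)=an^k+O(n^{k-1})$ with $k\in\NN$ and $0<a\in\QQ$.
\end{Theorem}

We recover the numerical part of the theorem of Falque and Thi\'ery \cite{FT}.

\begin{Corollary}
Let $G$ be a permutation group on an infinite set with $\varphi(n)<\infty$ orbits on $n$-subsets. If $\varphi$ is bounded by a polynomial, then it is of quasi-polynomial type and $\varphi(n)\sim an^k$ for some $a>0$ and $k\in\NN$.
\end{Corollary}

\begin{proof}
Take as relations the orbits of $G$ on tuples. The resulting structure has profile $\varphi$. A finite set can be moved away from any point whose orbit is infinite. So the kernel lies in the union of the finite orbits on points, which is finite.
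\end{proof}

We shall build a frame with the same age as $R$, one block at a time. The first lemma is a known property of kernels (compare \cite{PS}), and it supplies the columns.

\begin{Lemma}\label{copies}
Let $R$ be infinite with finite kernel $F$, and let $H\in\Age(R)$. Then there are pairwise disjoint non-empty finite sets $Y_1,Y_2,\ldots$ outside $F$ such that the substructures on $F\cup Y_t$ are isomorphic over $F$ and contain copies of $H$.
\end{Lemma}

\begin{proof}
For $X\in\Age(R)$ let $I(X)$ be the intersection of all copies of $X$ in $R$. The kernel is the directed union of the sets $I(X)$. Each $I(X)$ is already the intersection of finitely many copies. So $|I(X)|$ is the least size of the corresponding intersection inside a member of $\Age(R)$ containing $X$. Thus the cardinality of the kernel depends only on the age.

If $y\notin F$, then $R-y$ has the same age as $R$ and its kernel contains $F$. Its kernel therefore equals $F$. By induction, $\Age(R-Y)=\Age(R)$ for every finite set $Y$ disjoint from $F$.

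Enlarge $H$ so that $I(H)=F$ and $|H|>|F|$. We can now choose embeddings $f_1,f_2,\ldots$ of $H$ whose images are pairwise disjoint outside $F$. Passing to a subsequence, we may assume that the maps $f_t^{-1}$ agree on $F$. Put $Y_t=f_t(H)\setminus F$.
\end{proof}

Call a frame $M$ with fixed part $F$ \emph{admissible} if every $M(d)$ embeds in $R$ over $F$.

\begin{Lemma}\label{extend}
Let $M$ be an admissible frame, and let $Y_1,Y_2,\ldots$ be as in Lemma \ref{copies}. Then $M$ extends to an admissible frame with one more block, whose columns are isomorphic to $Y_1$ over $F$.
\end{Lemma}

\begin{proof}
Identify the sets $Y_t$ with one set $K_{m+1}$ by means of their isomorphisms over $F$. Given $n$, take $N$ large and embed $M(N,\ldots,N)$ in $R$ over $F$. Add $N$ of the sets $Y_t$, disjoint from the image, as the columns of a new block.

A choice of $n$ columns from each of the $m+1$ blocks induces a structure on $F\sqcup\bigsqcup_{i\leq m+1}([n]\times K_i)$. Only finitely many structures arise, independently of $N$, because the profile is finite. By the product Ramsey theorem there are $2n$ columns in each block among which all choices induce the same structure $X_n$.

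Every shift is a local isomorphism of $X_n$. Indeed, two copies of the chain $[n]$, glued along an increasing partial function, embed together in the chain $[2n]$. K\"onig's lemma, applied to the finite sets of shift invariant structures that arise for $n=1,2,\ldots$, yields the required frame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
We may assume that $R$ is infinite. Let $M_0$ be the substructure on the kernel $F$, an admissible frame without blocks. Suppose that $M_{m-1}$ has been constructed and that its age omits some $H\in\Age(R)$. Lemmas \ref{copies} and \ref{extend} extend it to an admissible frame $M_m$ such that $F\cup C_m$ does not embed in $M_{m-1}$, where $C_m$ is a column of the new block. We claim that this process stops.

For a finite subset $Y$ of $M_m$ outside $F$, let $p_Y(d)$ be the number of subsets of $M_m(d)-F$ that are isomorphic to $Y$ over $F$. Sorting these subsets by the columns they meet, we see that $p_Y$ is a linear combination of products $\prod_i\binom{d_i}{s_i}$. So it is a polynomial in $d$. Sorting pairs of subsets by their union, we see that $p_Yp_{Y'}$ is a linear combination of polynomials $p_{Y''}$ with $|Y''|\leq|Y|+|Y'|$.

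The polynomials $p_{C_1},\ldots,p_{C_m}$ are algebraically independent. In fact $p_{C_m}$ is non-zero and vanishes for $d_m=0$, while the others remain independent for $d_m=0$ by induction. A non-trivial relation, divided by the largest possible power of the last variable and restricted to $d_m=0$, would contradict this.

Let $s=\max_i|C_i|$. The monomials of degree at most $n/s$ in $p_{C_1},\ldots,p_{C_m}$ lie in the span of the $p_Y$ with $|Y|\leq n$. Therefore
\[
\binom{\lfloor n/s\rfloor+m}{m}\leq\psi_{|F|}(n)\qquad\text{for all } n.
\]
Thus $m$ is at most the exponent $D$ of Corollary \ref{marked}, and the claim follows.

Hence $\Age(R)=\Age(M_m)$ for some $m$. Now apply Corollaries \ref{frametame} and \ref{conclusion}.
\end{proof}

\section{Asymptotic behavior of the profile for bounded arities}

We now drop both the condition on the kernel and the assumption that the class is an age. By Example \ref{bad} the bound on the arities cannot be dropped as well.

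\begin{Theorem}\label{bounded}
Let $\Cc$ be a slow hereditary class with bounded arities. Then $\Cc$ is tame. Consequently $\varphi_\Cc$ is of quasi-polynomial type and eventually non-decreasing. If $\Cc$ has arbitrarily large members, then $\varphi_\Cc(n)=an^k+O(n^{k-1})$ with $k\in\NN$ and $0<a\in\QQ$.
\end{Theorem}

Let $r\geq1$ bound the arities. Two relations of the same arity that agree on all members with at most $r$ elements agree on all members. Since the profile is finite, we may delete repetitions and assume, for the rest of this section, that \emph{the signature is finite}.

A \emph{layout} of a finite structure $X$ is an identification of its underlying set with some $F\sqcup\bigsqcup_i([d_i]\times K_i)$ under which all shifts within this set are local isomorphisms. Its \emph{size} is $|F|+\sum_i|K_i|$. By moving the blocks with $d_i\leq r$ into $F$, which multiplies the size by at most $r$, we can arrange that $d_i>r$ for all $i$. Then $X=M(d)$ for a frame $M$: one evaluates a relation on a tuple by shifting the tuple into the first $r$ columns of each block. A frame is determined by $M(r,\ldots,r)$, so there are finitely many frames of each size. Hence a class is tame if and only if its members have layouts of bounded size.

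The next lemma recovers tameness from one-point deletions.

\begin{Lemma}\label{glue}
For every tame class $\Dc$ there is an integer $N$ with the following property. If $\Ec$ is tame, then so is the class of all finite structures $X$ which have more than $r$ points $y$ with $X-y\in\Dc$ and more than $N$ points $x$ with $X-x\in\Ec$.
\end{Lemma}

\begin{proof}
Choose $c$ such that each member of $\Dc$ has a layout of size at most $c$ with more than $r$ columns in every block. Put $N=(r+1)(c+1)$.

Let $X$ be as in the statement. Fix distinct points $y_0,\ldots,y_r$ with $X-y_i\in\Dc$, and such a layout of each $X-y_i$. There is a point $x$ with $X-x\in\Ec$ which differs from all $y_i$ and lies in none of the $r+1$ fixed parts. In the layout of $X-y_i$ let $W_i$ be a union of $r+1$ consecutive columns of one block, one of which contains $x$. The set
\[
W=\{y_0,\ldots,y_r\}\cup W_0\cup\cdots\cup W_r
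\]
has bounded cardinality.

Take a layout of $X-x$ of bounded size. Add to its fixed part the point $x$ and all columns that meet $W$. Cut the blocks at the removed columns, and regard the resulting intervals as separate blocks. The new arrangement has bounded size, and we claim that it is a layout of $X$.

Let $\sigma$ be one of its shifts. Then $\sigma$ is the identity on $W$, and away from $x$ it is a local isomorphism. Let $\mathbf a$ be a tuple of length at most $r$ in its domain. It omits some $y_i$, and it misses some column $C$ of $W_i$. The same then holds for $\sigma\mathbf a$.

Let $\tau$ be the shift of $X-y_i$, defined outside $C$, which is the identity outside $W_i$ and maps the $r$ columns of $W_i\setminus C$ onto the $r$ columns of $W_i$ not containing $x$. Then $\tau\mathbf a$ omits $x$, and $\sigma\tau\mathbf a=\tau\sigma\mathbf a$. So the tuples
\[
\mathbf a,\qquad \tau\mathbf a,\qquad \sigma\tau\mathbf a=\tau\sigma\mathbf a,\qquad \sigma\mathbf a
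\]
satisfy the same relations. Thus $\sigma$ is a local isomorphism of $X$.
\end{proof}

A \emph{bound} of a hereditary class is a finite structure outside the class all of whose proper substructures belong to it. The following statement is in the spirit of Pouzet's finiteness theorem \cite{P1}.

\begin{Corollary}\label{bounds}
A tame hereditary class $\Dc$ has finitely many bounds up to isomorphism.
\end{Corollary}

\begin{proof}
By Lemma \ref{glue} with $\Ec=\Dc$, the sufficiently large bounds form a tame class. No bound embeds properly in another, and $M(d)$ embeds in $M(d')$ whenever $d\leq d'$ componentwise. By Dickson's lemma there are only finitely many of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
Suppose that $\Cc$ is not tame, and consider a chain of non-tame hereditary subclasses. If its intersection were tame, it would have finitely many bounds by Corollary \ref{bounds}. Some class of the chain would omit them all and hence equal the intersection, which is absurd. By Zorn's lemma $\Cc$ therefore contains a minimal non-tame hereditary class $\Mc$.

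For $H\in\Mc$, the members of $\Mc$ containing no copy of $H$ form a proper hereditary subclass, which is tame. Since $\Mc$ is not a union of two tame classes, any two of its members embed in a third. Thus $\Mc=\Age(R)$, where $R$ is the union of a suitable increasing sequence of members. By Theorem \ref{kernel} the kernel of $R$ is infinite. For each point $x$ of the kernel, $\Age(R-x)$ is a proper subclass of $\Mc$ and so is tame.

Choose distinct points $y_0,\ldots,y_r$ in the kernel, and let $\Dc=\bigcup_i\Age(R-y_i)$. Let $N$ be the integer of Lemma \ref{glue}. Choose distinct points $x_0,\ldots,x_N$ in the kernel, and let $\Ec=\bigcup_j\Age(R-x_j)$. A finite substructure of $R$ which omits one of the chosen points belongs to $\Dc\cup\Ec$. One which contains them all belongs to the tame class of Lemma \ref{glue}. Hence $\Mc$ is tame, a contradiction.

So $\Cc$ is tame, and the remaining assertions follow from Corollary \ref{conclusion}.
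\end{proof}

\end{document}
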